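\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,cite}
\usepackage[a4paper,textwidth=16cm,textheight=23cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\Sup}{\mathcal S}
\newcommand{\gL}{\gamma_{L_g}}

\begin{document}

\title{The Geodesic Length Operator\\ in Weakly Coupled Quantum Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the anomalous dimension of the geodesic length at weak coupling, without truncating the operator. For metrics $e^{2\xi\phi}\delta_{\mu\nu}$ with a log-correlated Gaussian field $\phi$, in any dimension $d\ge2$, we prove that it equals $(2\pi)^{2/3}a_d\,\xi^{4/3}$ up to a higher power of $\xi$. The cutoff independent constant $a_d\ge1/20$ is the energy gained per logarithmic scale by an elastic line in a Brownian potential. Previously the order of magnitude was not established even for $d=2$. For tensor fluctuations we prove the same law for the leading logarithm, with a gauge independent coefficient. As an application we obtain the semiclassical asymptotics of the Hausdorff dimension of Liouville quantum gravity.
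\end{abstract}

\section{Introduction}

Attempts to extract observables from the Asymptotic Safety program \cite{W,R} soon encounter the geodesic distance. Since coordinates have no invariant meaning, it is natural to label a correlation function by a separation which the fluctuating metric itself measures. Its scaling behaviour then involves the anomalous dimension $\gL$ of the geodesic length $L_g$.

Pagani and Reuter \cite{PR} proposed to compute such dimensions from a flow equation for composite operators. For two dimensional metrics $e^{2\chi}\delta_{\mu\nu}$ with action $\kappa\int\chi(-\Box)\chi$ they found that $\gL$ equals the dimension $\gamma_L=-1/(8\pi\kappa)$ of a prescribed curve. Their computation neglects operator mixing, and they cautioned that mixing may separate the two numbers. The same equality appeared in higher dimensions in the approximation of \cite{BP}; see \cite{HKS,KS} for other geometric operators. What becomes of it when the minimization over curves is carried out exactly?

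In probability theory this is the problem of Liouville first passage percolation. With $\xi^2=1/(4\pi\kappa)$ small, the best bounds in $d=2$ are, to our knowledge,
\begin{equation}\label{known}
c\,\frac{\xi^{4/3}}{\log(1/\xi)}\le\gL\le\sqrt2\,\xi .
\end{equation}
The lower bound is due to Ding and Goswami \cite{DGo}. They discovered the power $4/3$, and their result already shows that $\gL$ and $\gamma_L$ have opposite signs. For the upper bound see \cite{DG,GP}. The recent improvements in \cite{CC} leave it unchanged at small $\xi$. For $d>2$ the exponent was constructed in \cite{DGZ} and estimated in \cite{DGZ,CZ}; the upper bounds we know of are again linear in $\xi$.

Here we close the gap in (\ref{known}) and identify the coefficient. We prove that for every $d\ge2$, as $\xi\to0$,
\begin{equation}\label{main0}
\gL=(2\pi)^{2/3}a_d\,\xi^{4/3}+O\Big(\xi^{7/5}\sqrt{\log(1/\xi)}\Big),\qquad \tfrac1{20}\le a_d<\infty .
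\end{equation}
The constant $a_d$ is defined by a variational problem for a line in a Brownian potential. For $d=2$ that problem was analyzed by Otto, Palmieri and Wagner \cite{OPW,OP}, and $a_2$ is their constant $a^*$. Cheng, Otto and Palmieri \cite{COP} showed that $a^*$ also governs a planar isoperimetric problem with white noise. Their combination of geometric linearization and iteration over scales is the closest precedent for our strategy. The use of chaining for such problems goes back to Leighton and Shor and to Talagrand \cite{LS,T}, and the coarse graining of paths follows the pattern of \cite{DGo,DGZ}.

The main new ingredient is a renormalization step which integrates out about $\xi^{-2/5}$ octaves at once. Over this range the metric is still nearly flat, so that the length can be linearized. The geodesic gains a relative amount of order $\xi^{14/15}$, whereas we show that joining successive steps costs only $O(\xi\sqrt{\log(1/\xi)})$.

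Section \ref{sec:setup} defines the model. In section \ref{sec:graphs} we replace arbitrary curves by graphs, and in section \ref{sec:brown} we compare the problem for graphs with the Brownian one. Section \ref{sec:RG} contains the renormalization step and completes the proof of (\ref{main0}). Tensor fluctuations are treated in section \ref{sec:tensor}. The Appendix derives the consequence for the Hausdorff dimension of Liouville gravity.

\section{The geodesic length and its anomalous dimension}\label{sec:setup}

In this section we regularize the metric, define $\gL$, and collect the Gaussian estimates needed later.

\subsection{The regularized metric}

We adopt the cutoff of \cite{DGZ}. Let $K\ge0$ be a smooth, radial, compactly supported function on $\RR^d$ with $\int K^2=1$, and let $W$ be white noise on $\RR^d\times(0,\infty)$. For integers $0\le i\le j$ put
\begin{equation}
\phi_{i,j}(x)=\int_{2^{-j}}^{2^{-i}}\!\!\int_{\RR^d}K\Big(\frac{x-y}{s}\Big)s^{-(d+1)/2}\,W(dy,ds),\qquad \phi_n\equiv\phi_{0,n}.
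\end{equation}
Thus $\phi_n$ contains the modes between an IR cutoff $k=1$ and a UV cutoff $\Lambda=2^n$. These fields are smooth, and their laws are Euclidean invariant. Disjoint ranges of scales are independent, and $\phi_{i,j}(2^{-i}\,\cdot)$ has the law of $\phi_{j-i}$. Moreover $\phi_{i,j}(x)$ depends only on the noise within distance $C2^{-i}$ of $x$. Throughout, $C$ and $c$ are positive constants which depend only on $d$, $K$ and, where it occurs, the angular part of the propagator. The coupling $\xi>0$ is assumed small in terms of these constants.

The propagator is
\begin{equation}\label{prop}
\av{\phi_n(x)\phi_n(0)}=\int_{2^{-n}}^1\frac{ds}{s}(K*K)(x/s)=\int d^dp\,S_n(p)e^{ipx},
\end{equation}
where, with $\Omega_d$ the area of the unit sphere in $\RR^d$,
\begin{equation}
S_n(p)=\frac{F(2^{-n}|p|)-F(|p|)}{\Omega_d|p|^d},\qquad F(z)=\int_{|p|>z}\frac{d^dp}{(2\pi)^d}|\hat K(p)|^2 .
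\end{equation}
The profile $F$ decreases rapidly from $F(0)=1$. In particular $1-F(z)\le Cz^2$ and $F(z)\le C/z^2$. The propagator equals $n\log2$ at $x=0$ and lies between $0$ and $\log_+(C/|x|)$.

Consider the metric $g_{\mu\nu}=e^{2\xi\phi_n}\delta_{\mu\nu}$. The mean length of a prescribed curve is proportional to $(\Lambda/k)^{-\gamma_L}$ with $\gamma_L=-\xi^2/2$. For $\xi^2=1/(4\pi\kappa)$ this is the value in \cite{PR}. Now let $D_n$ be the infimum of the $g$-lengths of rectifiable curves joining $0$ to $e_1=(1,0,\dots,0)$ inside $(-2,2)^d$. By \cite[Proposition 1.1]{DGZ}, for each fixed $\xi>0$ there is a number $\gL$, denoted $1-\xi Q$ there, such that
\begin{equation}\label{defgamma}
\mathrm{median}(D_n)=2^{-n\gL+o(n)},\qquad n\to\infty .
\end{equation}
This defines the anomalous dimension of the geodesic length, in the same convention as $\gamma_L$.

The following heuristic, essentially that of \cite{DGo}, explains the power $4/3$; the proof does not use it. In a single octave, a curve of slope $\theta\ll1$ needs $1/\theta$ correlation lengths to move sideways into an independent region. By choosing favourable regions it gains a fraction $\xi\sqrt\theta$ of its length, while the detour costs $\theta^2$. The optimum is $\theta\sim\xi^{2/3}$. The expansion in $p\cdot(x_0-y_0)$ employed in \cite{PR} does not see this effect, which comes from wavelengths much shorter than the separation of the endpoints $x_0,y_0$.

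\subsection{Gaussian estimates}

We use three standard inequalities \cite{AT,T}. The first is Gaussian concentration (Borell's inequality). If $M=\sup_a(G_a+c_a)$ is finite, with $G_a$ a centered Gaussian process of variance at most $\varsigma^2$ and $c_a$ deterministic, then
\begin{equation}\label{borell}
\av{e^{\lambda(M-\av M)}}\le e^{\lambda^2\varsigma^2/2},\qquad \PP\big(\pm(M-\av M)>\lambda\big)\le e^{-\lambda^2/2\varsigma^2}\qquad(\lambda\ge0).
\end{equation}
The second is the Sudakov--Fernique inequality: of two centered Gaussian processes, the one with larger mean square increments has the larger expected supremum. The third is Dudley's bound, stated in (\ref{dudley}) below.

Let $\U$ be the ball of radius $4d$ around $0$, and let $\|\cdot\|_\infty$, applied to a field, be the supremum over $\U$. Cover $\U$ by $C2^{dn}$ cubes of side $2^{-n}$. On each cube $|\phi_n|+2^{-n}|\nabla\phi_n|$ has an expected supremum at most $C\sqrt n$. This follows from the Sobolev inequality, because $\int S_n\le Cn$ and $\int|p|^{2j}S_n\le C_j4^{jn}$ for $j\ge1$. By (\ref{borell}) and a union bound, the supremum over $\U$ exceeds $\lambda\ge Cn$ with probability at most $e^{-c\lambda^2/n}$. Hence, for a large constant $C_1$, the event
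\begin{equation}
\G=\big\{\|\phi_n\|_\infty+2^{-n}\|\nabla\phi_n\|_\infty\le C_1n\big\}
\end{equation}
satisfies, whenever $\xi n\le1$,
\begin{equation}\label{good}
\PP(\G^c)\le e^{-4dn},\qquad \av{e^{\xi\|\phi_n\|_\infty}\mathbf 1_{\G^c}}\le Ce^{-n}.
\end{equation}
We shall measure the deviation from flatness by
\begin{equation}\label{eta}
\eta\equiv(2C_1+2)\,\xi n .
\end{equation}

\section{Reduction from curves to graphs}\label{sec:graphs}

A geodesic need not be a graph over the segment between its endpoints. In this section we show that in a nearly flat metric it can be replaced by one. The argument is deterministic. It is a version of the Lipschitz approximation familiar from minimal surface theory; compare \cite{RW,COP}.

Write $x=(t,x_\perp)\in\RR\times\RR^{d-1}$. Let $\HH$ be the space of absolutely continuous $f:[0,1]\to\RR^{d-1}$ with $f(0)=f(1)=0$ and finite energy $\E(f)=\frac12\int_0^1|f'|^2dt$. Let $P:[0,\ell]\to\RR^d$ join $0$ to $e_1$, parametrized by Euclidean arc length $s$. Let $v$ be a Borel function with $|v|\le\eta\le1/100$ on the convex hull of $P$, and put $\tau=\sqrt\eta$.

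\noindent{\bf(1)} The excess $e(s)=1-\dot t(s)$ is non-negative and has integral $\ell-1$. Let $O$ be the union of all open intervals $I\subset(0,\ell)$ with $\int_Ie>\tau|I|$. Every compact subset of $O$ is covered by finitely many of them, with no point in more than two. Therefore
\begin{equation}\label{O}
|O|\le2(\ell-1)/\tau .
\end{equation}
If a closed interval contains a point of $(0,\ell)\setminus O$, the mean of $e$ over it is at most $\tau$. Otherwise a slight enlargement of the interval would place that point in $O$.

\noindent{\bf(2)} Define $\tilde P$ to be $P$ outside $O$ and the affine interpolation of $P$ on each component of $O$. It has speed at most one and lies in the convex hull of $P$. If $O=(0,\ell)$ it is the graph of $f=0$. Otherwise each component of $O$ has an endpoint in $(0,\ell)\setminus O$, so the first component of the velocity of $\tilde P$ is at least $1-\tau$ on $O$. The same holds almost everywhere outside $O$ by Lebesgue's differentiation theorem. In both cases $\tilde P$ is the graph of some $f\in\HH$ with $|f'|^2\le(1-\tau)^{-2}-1\le3\tau$. In particular $|f'|\le1$ and $|f|\le1/2$. Since $\tilde P$ is not longer than $P$,
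\begin{equation}\label{excess}
\ell-1\ge\int_0^1\big(\sqrt{1+|f'|^2}-1\big)dt\ge(1-\tau)\E(f).
\end{equation}

\noindent{\bf(3)} Replacing $ds$ by $\dot t\,ds$ changes $\int_Pv\,ds$ by at most $\eta(\ell-1)$. Replacing $P$ by $\tilde P$ changes it by at most a further $2\eta|O|$, because their positions and velocities agree almost everywhere outside $O$. By (\ref{O}),
\begin{equation}\label{vdiff}
\Big|\int_Pv\,ds-\int_0^1v(t,f(t))\,dt\Big|\le5\tau(\ell-1).
\end{equation}
Together with (\ref{excess}) this gives
\begin{equation}\label{graph}
\boxed{\ \int_P(1+v)\,ds\ge1+\int_0^1v(t,f(t))\,dt+(1-6\sqrt\eta)\,\E(f).\ }
\end{equation}

\section{Graphs in a Brownian potential}\label{sec:brown}

We now study the functional on the right of (\ref{graph}). With section \ref{sec:tensor} in mind, let $\psi$ be a centered stationary Gaussian field with spectral density $S_n(p)\,\Sigma(p_1^2/p^2)$. Here $\Sigma\ge0$ is a fixed Lipschitz function on $[0,1]$, and $\sigma^2\equiv\Sigma(0)$. The case $\psi=\phi_n$ is $\Sigma\equiv1$. For $\frac12\le b\le2$ define
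\begin{equation}\label{J}
X(f)=\int_0^1\psi(t,f(t))\,dt,\qquad J_n(b)=\inf_{f\in\HH,\ |f|\le1/2}\big[\xi X(f)+b\,\E(f)\big].
\end{equation}
Note that $|J_n(b)|\le\xi\|\psi\|_\infty$.

The Brownian potential is the centered Gaussian process $B$ on $\HH$ with
\begin{equation}
B(0)=0,\qquad\av{(B(u)-B(\bar u))^2}=\int_0^1|u-\bar u|\,dt .
\end{equation}
Let $V_n\subset\HH$ consist of the functions which are linear between consecutive multiples of $2^{-n}$, and put
\begin{equation}\label{A}
A_n=\Big\langle\sup_{u\in V_n}\big[B(u)-\E(u)\big]\Big\rangle\ge0 .
\end{equation}
These numbers depend on $n$ and $d$ only. Since $B(\mu\,\cdot)$ has the law of $\sqrt\mu\,B$, replacing $B-\E$ by $\alpha B-b\E$, with $\alpha\ge0$, multiplies (\ref{A}) by $\alpha^{4/3}b^{-1/3}$.

\subsection{Comparison of the two problems}

Assume $2\le n\le2\xi^{-2/5}$. Put $\theta=\xi^{2/3}$ and $\tilde X(u)=-\theta^{-1/2}[X(\theta u)-X(0)]$. Then
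\begin{equation}\label{rescaled}
-\xi^{-4/3}\av{J_n(b)}=\Big\langle\sup_{|u|\le1/(2\theta)}\big[\tilde X(u)-b\,\E(u)\big]\Big\rangle .
\end{equation}
Write $\|\cdot\|$ for the norm of $L^2[0,1]$ and $\HH_R=\{u\in\HH:\|u'\|\le R\}$, with $R\ge1$. Below $u,\bar u\in\HH_R$, so that $\rho\equiv\|u-\bar u\|\le R$.

\noindent{\bf(1) Increments.} Substituting $p=(\omega,q/\theta)$ in the spectral representation gives
\begin{equation}\label{spec}
\av{(\tilde X(u)-\tilde X(\bar u))^2}=\int\frac{d\omega\,d^{d-1}q}{\Omega_d|q|^d}\,w\,|\Psi|^2,\qquad
\Psi=\int_0^1e^{i\omega t}\big(e^{iqu}-e^{iq\bar u}\big)dt,
\end{equation}
where, with $\epsilon=\theta^2\omega^2/q^2$ and $p^2=(1+\epsilon)q^2/\theta^2$,
\[
w=(1+\epsilon)^{-d/2}\,\Sigma\Big(\frac{\epsilon}{1+\epsilon}\Big)\big[F(2^{-n}|p|)-F(|p|)\big].
\]
If $w$ is replaced by $\sigma^2$, the integral in (\ref{spec}) becomes $2\pi\sigma^2\int|u-\bar u|\,dt$. This follows from Plancherel's theorem in $\omega$ and from $\int d^{d-1}q\,|q|^{-d}(1-\cos qy)=\frac12\Omega_d|y|$. We may therefore construct $\tilde X$ and $\sqrt{2\pi}\,\sigma B$ from a single white noise in $(\omega,q)$, with amplitudes $\sqrt w$ and $\sigma$. Their difference $\Delta$ satisfies (\ref{spec}) with $w$ replaced by
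\begin{equation}\label{wdiff}
(\sqrt w-\sigma)^2\le|w-\sigma^2|\le C\Big[\min(1,\epsilon)+\min\Big(1,\frac{\theta^2}{q^2}\Big)+\min\Big(1,\frac{q^2}{4^n\theta^2}\Big)\Big].
\end{equation}
The last inequality is trivial for $\epsilon\ge1$. For $\epsilon\le1$ it follows from the properties of $F$ and $\Sigma$.

The function $e^{iqu}-e^{iq\bar u}$ vanishes at $t=0,1$. Plancherel's theorem, applied to it and to its derivative, yields
\[
\int d\omega\,|\Psi|^2\le C\min(1,q^2\rho^2),\qquad\int d\omega\,\omega^2|\Psi|^2\le Cq^2R^2 .
\]
The remaining radial measure is $C\,dq/q^2$. The first term of (\ref{wdiff}) thus contributes at most $C\int_0^\infty dq\,q^{-2}\min(q^2\rho^2,\theta^2R^2)\le C\theta R\rho$. The second contributes at most $C\theta\rho^2\le C\theta R\rho$, and the third at most $C\min(\rho,2^{-n}/\theta)$. Using also $w\le CF(2^{-n}|q|/\theta)$ in (\ref{spec}), we find
\begin{align}
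\av{(\Delta(u)-\Delta(\bar u))^2}&\le C\big[\theta R\rho+\min(\rho,2^{-n}/\theta)\big],\label{incD}\\
\av{(\tilde X(u)-\tilde X(\bar u))^2}&\le C\min(\rho,2^n\rho^2).\label{incX}
\end{align}
The mean square increment of $B$ is at most $\rho$.

\noindent{\bf(2) Chaining.} The Sobolev ball $\HH_R$ is covered by $e^{CN_j}$ balls of $L^2$-radius $2^{-j}R$, with $N_j=2^j$ \cite{BS}. For $V_n\cap\HH_R$ and $j>n$ we may take $N_j=2^n(1+j-n)$ instead, since $\dim V_n\le(d-1)2^n$. Suppose a centered Gaussian process $G$ on one of these sets has mean square increments at most $m(\rho)$, with $m$ non-decreasing and $m(2\rho)\le4m(\rho)$. Dudley's bound states that
\begin{equation}\label{dudley}
\Big\langle\sup_{\|u-\bar u\|\le2^{-i}R}|G(u)-G(\bar u)|\Big\rangle\le C\sum_{j\ge i}\sqrt{N_j\,m(2^{-j}R)} .
\end{equation}
Let $u^{(n)}\in V_n$ be the linear interpolation of $u$. It satisfies $\E(u^{(n)})\le\E(u)$ and $\|u-u^{(n)}\|\le2^{-n}R$. For $G=\tilde X$ the summands in (\ref{dudley}) are $C\min(\sqrt R,2^{(n-j)/2}R)$. Taking $i=0$ and $i=n$ gives
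\begin{equation}\label{c1}
\Big\langle\sup_{\HH_R}|\tilde X|\Big\rangle\le C\sqrt R\,(n+\log R),\qquad
\Big\langle\sup_{\HH_R}|\tilde X(u)-\tilde X(u^{(n)})|\Big\rangle\le C\sqrt R\log(2R).
\end{equation}
For $G=\Delta$ the summands with $j\le n$ are at most $C[\sqrt\theta R+\min(\sqrt R,2^{(j-n)/2}\theta^{-1/2})]$, and those with $j>n$ add up to at most $C(\sqrt\theta R+\sqrt R)$. Treating $B$ in the same way, we get
\begin{equation}\label{c2}
\Big\langle\sup_{V_n\cap\HH_R}|B|\Big\rangle\le C\sqrt R\,n,\qquad
\Big\langle\sup_{V_n\cap\HH_R}|\Delta|\Big\rangle\le C\big(\sqrt\theta\,Rn+\sqrt R\log(1/\theta)\big).
\end{equation}

\noindent{\bf(3) Localization.} Let $R_0=C_2n^{2/3}$ with $C_2$ large. For $R\ge R_0$ the expected supremum of $\tilde X$ on $\HH_{2R}$ is at most $R^2/8$, and its variance there is at most $CR$. Outside $\HH_R$ we have $b\E\ge R^2/4$. By (\ref{borell}), the positive part of the supremum of $\tilde X-b\E$ over $\HH_{2R}\setminus\HH_R$ has mean at most $C\sqrt R\,e^{-cR^3}$.

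We sum this over $R=2^iR_0$. The supremum over $\HH_{R_0}$ is non-negative, and $\HH_{R_0}$ respects the constraint in (\ref{rescaled}) because $\theta R_0\to0$. Hence restricting (\ref{rescaled}) to $\HH_{R_0}$ changes it by $O(1)$. The same argument applies to $B$ and $\sqrt{2\pi}\sigma B$ on $V_n$. In particular (\ref{c2}) gives the preliminary bound
\begin{equation}\label{crude}
A_n\le Cn^{4/3}.
\end{equation}

On $\HH_{R_0}$ we pass to $V_n$ by the second bound in (\ref{c1}), and then from $\tilde X$ to $\sqrt{2\pi}\sigma B$ by the second bound in (\ref{c2}). Uniformly in $b$, the result is
\begin{equation}\label{compare}
\boxed{\ -\xi^{-4/3}\av{J_n(b)}=(2\pi\sigma^2)^{2/3}b^{-1/3}A_n+O\big(\xi^{1/3}n^{5/3}+n^{1/3}\log(1/\xi)\big).\ }
\end{equation}

\subsection{A lower bound on the energy gain}

To see that $A_n$ grows at least linearly we use a hierarchy of tents, a device familiar from matching problems \cite{T}. Let $n$ be even, and let $I$ run over the $4$-adic subintervals of $[0,1]$ of length $4^{-j}$, $0\le j<n/2$. Let $T_I$ be the symmetric tent of height one on $I$. For signs $\varepsilon_I=\pm1$ put $u_\varepsilon=\frac19\sum_I\varepsilon_I|I|T_I$, pointing in a fixed transverse direction. The derivatives of the tents are orthogonal, so $\E(u_\varepsilon)=\frac n2\cdot\frac2{81}$.

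For two sign configurations let $\sum'$ run over the maximal intervals on which they differ. On such an interval the coarser tents cancel in $u_\varepsilon-u_{\varepsilon'}$. The tent $T_I$ contributes $\pm|I|^2/9$ to its integral over $I$, and all finer tents together at most one third of that. Consequently
\[
\av{(B(u_\varepsilon)-B(u_{\varepsilon'}))^2}\ge\tfrac2{27}\,{\textstyle\sum'}|I|^2 .
\]
Compare this with the process $\frac16\sum_I|I|\,G_{I,\varepsilon}$. Here we take one independent standard Gaussian for each $I$ and each choice of the signs of $I$ and of the intervals containing it. Its mean square increments are at most $\frac1{36}\cdot2\cdot\frac43\sum'|I|^2=\frac2{27}\sum'|I|^2$. Choosing the signs from coarse to fine, we can select at each $I$ the larger of two independent Gaussians, which has mean $1/\sqrt\pi$. The Sudakov--Fernique inequality gives
\begin{equation}\label{positive}
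\boxed{\ A_n\ge\frac n2\Big(\frac1{6\sqrt\pi}-\frac2{81}\Big)\ge\frac{n\log2}{20}\qquad(n\text{ even}).\ }
\end{equation}

\section{Renormalization of the geodesic length}\label{sec:RG}

The limit in (\ref{defgamma}) is taken at fixed $\xi$, and there the metric is far from flat. We reach it by iteration. In this section $\psi=\phi_n$, and the number $n$ of octaves per step is any integer with
\begin{equation}\label{window}
\xi^{-2/5}\le n\le2\xi^{-2/5}.
\end{equation}
Then $\eta$ in (\ref{eta}) is of order $\xi^{3/5}$, so that $\eta^2\le\xi$ and $2^{-n}\le\xi$. The number of octaves already treated is called $N$. No constant will depend on $N$.

\subsection{Upper bound on the distance}

Let $M_N$ be the mean distance from $0$ to $e_1$ for the field $\phi_N$, with curves confined to the open ball $\BB(0,2)$. Then $\av{D_N}\le M_N$ and $M_0=1$. Put $b_+=1+2\eta$, $n'=n+\lceil\log_2n\rceil$ and $r=2^{-n'}$.

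\noindent{\bf(1)} On $\G$ choose an $f$ which attains $J_n(b_+)$ up to an error $\xi$. Taking the first such element of a countable dense set makes $f$ a measurable function of $\phi_n$. On $\G^c$ take $f=0$. On $\G$ the graph $\Gamma$ of $f$ satisfies
\begin{equation}\label{up1}
\int_\Gamma e^{\xi\phi_n}ds\le\int_0^1(1+\xi\phi_n+\eta^2)\big(1+\tfrac12|f'|^2\big)dt\le1+J_n(b_+)+2\xi .
\end{equation}

\noindent{\bf(2)} Starting at $z_0=0$, let $z_{i+1}$ be the first subsequent point of $\Gamma$ at distance $r$ from $z_i$. When no such point remains, reach $e_1$ by two additional steps of length exactly $r$, which is possible for $d\ge2$. The balls $\BB_i=\BB(z_i,2r)$ lie in $\BB(0,2)$. On $\G$ the field $\phi_n$ varies by at most $4C_1$ on each of them. Every step but the last two corresponds to an arc of $\Gamma$ in $\BB_i$ of length at least $r$. So (\ref{up1}) implies, on $\G$,
\begin{equation}\label{up2}
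r\sum_i\exp\big(\xi\sup_{\BB_i}\phi_n\big)\le1+J_n(b_+)+C\xi .
\end{equation}
On $\G^c$ the left side is at most $2e^{\xi\|\phi_n\|_\infty}$. By (\ref{good}), inequality (\ref{up2}) therefore holds for the expectation values of both sides.

\noindent{\bf(3)} Join $z_i$ to $z_{i+1}$ inside $\BB_i$ by a curve which is almost shortest for the field $\phi_{n',n'+N}$. Given $\phi_n$, the infimum of these lengths has mean $rM_N$, by scaling and Euclidean invariance. The intermediate field $\phi_{n,n'}$ is independent of the other two. Its supremum over $\BB_i$ has mean at most $C$, and its variance is at most $C\log n$. By (\ref{borell}) it contributes a factor of at most $e^{C\xi+C\xi^2\log n}\le1+C\xi$. Concatenating the curves we obtain
\begin{equation}\label{Zp}
M_{N+n'}\le Z_+M_N,\qquad Z_+=1+\av{J_n(b_+)}+C\xi .
\end{equation}
A median is at most twice the mean, so iteration of (\ref{Zp}) gives
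\begin{equation}\label{lowergamma}
\boxed{\ \gL\ge-\frac{\log Z_+}{n'\log2}.\ }
\end{equation}

\subsection{Averages of local fluctuations along graphs}

For the opposite inequality we must limit the gain which a curve can make by seeking out favourable small regions. For a function $U\ge0$ let $\Sup[U]$ be the supremum of $\int_0^1U\,dt$ over all graphs in $\U$ of slope at most one over a unit segment. The segment may have any position and direction, and $t$ is the coordinate along it. We estimate $\Sup$ by a lattice animal count \cite{CGGK}.

\noindent{\bf(1)} Attach variables $\zeta_Q\ge0$ to the cubes $Q$ of the grid $2^{-j}\mathbb Z^d$. Assume that $\PP(\zeta_Q>\lambda)\le2e^{-\lambda^2/\beta^2}$ for all $\lambda\ge0$, so that $\langle e^{\zeta_Q^2/2\beta^2}\rangle\le3$. Assume also that $\zeta_Q$ depends only on the noise within distance $C2^{-j}$ of $Q$. The cubes then fall into a bounded number $\nu$ of classes, each consisting of independent variables. Let $\zeta^*(x)$ be the largest $\zeta_Q$ with $\mathrm{dist}(x,Q)\le2^{-j}$.

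The cubes within distance $2^{-j}$ of one of our graphs form a connected set $\mathcal A$ with at most $C2^j$ elements. There are at most $e^{C2^j}$ such sets. The Cauchy--Schwarz inequality, and H\"older's inequality applied to the classes, give
\[
\Big(\int_0^1\zeta^*dt\Big)^2\le C2^{-j}\sum_{Q\in\mathcal A}\zeta_Q^2,\qquad
\Big\langle\exp\sum_{Q\in\mathcal A}\frac{\zeta_Q^2}{2\nu\beta^2}\Big\rangle\le3^{|\mathcal A|}.
\]
Markov's inequality and a union bound over $\mathcal A$ yield
\begin{equation}\label{animal}
\PP\big(\Sup[\zeta^*]>\beta(C+\lambda)\big)\le\exp(-c\,2^j\lambda^2),\qquad\lambda\ge0 .
\end{equation}

\noindent{\bf(2)} We apply this to the local oscillation $U_n(x)=2^{1-n}\sup_{\BB(x,2^{1-n})}|\nabla\phi_n|$. For $1\le j\le n$ let $\zeta^{(j)}_Q$ be the supremum of $2^{-j}|\nabla\phi_{j-1,j}|$ within distance $2^{1-j}$ of a cube $Q$ of side $2^{-j}$. By scaling and (\ref{borell}), these variables satisfy the above assumptions with the same constant $\beta$ for all $j$. Moreover $U_n\le\sum_j2^{1+j-n}\zeta^{(j)*}$. Summing (\ref{animal}) over $j$, with $\lambda$ shifted by a constant, we find
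\begin{equation}\label{osc}
\PP\big(\Sup[U_n]>C+\lambda\big)\le e^{-c\lambda^2},\qquad\lambda\ge0 .
\end{equation}

\subsection{Lower bound on the distance}

Consider the curves which start in $[0,1]^d$ and stop on first reaching Euclidean distance one from their starting point. Let $Y_N$ be the infimum of $\int e^{\xi\phi_N}ds$ over them. Clearly $D_N\ge Y_N$ and $Y_0=1$. For a number $y>0$ consider the property
\begin{equation}\label{hyp}
\PP\big(Y_N<(1-\xi\lambda)y\big)\le2e^{-\lambda^2/\beta^2}\qquad\text{for }0\le\lambda\le\lambda_0\equiv\beta\sqrt{2dn},
\end{equation}
where the constant $\beta$ will be fixed in step (4). It holds for $(N,y)=(0,1)$. We assume it for $(N,y)$ and derive it for $(N+n,Z_-y)$, with $Z_-$ given in (\ref{Zm}). From now on $r=2^{-n}$ and $b_-=1-6\sqrt\eta$.

\noindent{\bf(1) Small crossings.} For each grid cube $Q$ of side $r$, let $rY_Q$ be the infimum of $\int e^{\xi\phi_{n,n+N}}ds$ over the curves which start in $Q$ and stop on first reaching distance $r$ from their starting point. Each $Y_Q$ has the law of $Y_N$ and depends only on the noise within distance $Cr$ of $Q$. Call $Q$ bad if $Y_Q<(1-\xi\lambda_0)y$, and define
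\[
\zeta_Q=\min\big\{\lambda_0,\ \xi^{-1}(1-Y_Q/y)_+\big\}.
\]
Unless $Q$ is bad, $Y_Q\ge(1-\xi\zeta_Q)y$. By (\ref{hyp}), the bound (\ref{animal}) applies to these variables with $j=n$.

A given cube is bad with probability at most $2e^{-2dn}$. The probability that one of the $\nu$ classes has two bad cubes meeting $\U$ is thus at most $C(2^{dn}e^{-2dn})^2$. Let $\G'$ be the event that $\G$ holds, that at most $\nu$ bad cubes meet $\U$, and that $\Sup[\zeta^*]\le C\beta$. For small $\xi$,
\begin{equation}\label{Gprime}
1-\PP(\G')\le e^{-4dn}+C4^{dn}e^{-4dn}+e^{-c2^n}\le e^{-2dn}.
\end{equation}
Steps (2) and (3) take place on $\G'$.

\noindent{\bf(2) Coarse graining.} Let $P$ be any curve in the definition of $Y_{N+n}$, and let $z_0$ be its starting point. As long as its endpoint is farther than $r$ from $z_i$, let $z_{i+1}$ be the \emph{last} point of $P$ in the closed ball of radius $r$ around $z_i$. Consecutive points are at distance exactly $r$, and any two are at distance at least $r$. Hence the construction terminates, and at most $C$ of the $z_i$ lie in bad cubes. Define
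\[
v=\xi(\phi_n-U_n-\zeta^*)-\eta^2 .
\]
Within distance $2$ of $[0,1]^d$ we have $|\phi_n|+U_n\le2C_1n$ and $\zeta^*\le\lambda_0\le n$, so that $|v|\le\eta$ there.

Suppose $z_i$ lies in a cube $Q$ which is not bad. The part of $P$ from $z_i$ to $z_{i+1}$ begins with a crossing from $z_i$ to the boundary of $\BB(z_i,r)$. For every $x$ on the chord $[z_i,z_{i+1}]$, its $g$-length is therefore at least
\[
rY_Q\exp\big(\xi\inf_{\BB(z_i,r)}\phi_n\big)\ge ry\,\big(1-\xi\zeta^*(x)\big)\,e^{\xi(\phi_n(x)-U_n(x))}\ge ry\,\big(1+v(x)\big).
\]
We average over $x$ and sum over $i$. The $g$-length of $P$ is at least $y$ times the integral of $1+v$ along the polygon through the $z_i$, minus $Cry$ for the bad cubes.

\noindent{\bf(3) Linearization.} Fix in advance a family of at most $\xi^{-C}$ unit segments, such that every unit segment starting in $[0,1]^d$ has its endpoints within $\xi$ of those of a member. For a member $a$ let $J_n^a$ be the quantity $J_n(b_-)$ with $a$ in place of $[0,e_1]$. Prolong the polygon to the endpoints of a suitable member. This adds a length of at most $2\xi+r$. Now (\ref{graph}) applies. Since $P$ was arbitrary,
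\begin{equation}\label{low1}
Y_{N+n}/y\ge1+\min_aJ_n^a-\xi\Sup[U_n]-C(1+\beta)\xi .
\end{equation}

\noindent{\bf(4) Closing the induction.} By (\ref{prop}), for every $f$,
\[
\av{X(f)^2}\le\int_0^1\!\!\int_0^1\log_+\frac{C}{|t-t'|}\,dt\,dt'\le C .
\]
Thus (\ref{borell}) applies to each $-J_n^a$ with $\varsigma^2=C\xi^2$, and all the $J_n^a$ have the same law. A union bound over $a$, combined with (\ref{osc}), gives for $\lambda\ge0$
\begin{equation}\label{low2}
\PP\Big(\min_aJ_n^a-\xi\Sup[U_n]<\av{J_n(b_-)}-C\xi\sqrt{\log(1/\xi)}-\xi\lambda\Big)\le e^{-c_0\lambda^2}.
\end{equation}
This estimate involves $\phi_n$ alone, so \emph{the constant $c_0$ does not depend on $\beta$}. We may therefore fix $\beta^2=4/c_0$. With a sufficiently large $C$ put
\begin{equation}\label{Zm}
Z_-=1+\av{J_n(b_-)}-C\xi\sqrt{\log(1/\xi)} .
\end{equation}
For small $\xi$ we have $Z_-\ge\frac12$, hence $(1-\xi\lambda)Z_-\le Z_--\xi\lambda/2$. Equations (\ref{Gprime}), (\ref{low1}) and (\ref{low2}) then show that for $0\le\lambda\le\lambda_0$
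\[
\PP\big(Y_{N+n}<(1-\xi\lambda)Z_-y\big)\le e^{-c_0\lambda^2/4}+e^{-2dn}\le2e^{-\lambda^2/\beta^2}.
\]
This is (\ref{hyp}) for $(N+n,Z_-y)$. By induction the median of $D_{jn}$ is at least $(1-\xi\lambda_0)Z_-^j$ for all $j$, and so
\begin{equation}\label{uppergamma}
\boxed{\ \gL\le-\frac{\log Z_-}{n\log2}.\ }
\end{equation}

\subsection{The anomalous dimension}

We insert (\ref{compare}), with $\sigma=1$, into (\ref{lowergamma}) and (\ref{uppergamma}). By (\ref{crude}) we have $|1-Z_\pm|\le C\xi^{4/5}$, so that $-\log Z_\pm=1-Z_\pm+O(\xi)$. Table \ref{tab} lists all errors after division by $\xi^{4/3}n$. Its last two rows use (\ref{crude}).

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
origin & bound & order in the range (\ref{window})\\
\hline\hline
(\ref{Zp}) and (\ref{Zm}) & $\xi^{-1/3}n^{-1}\sqrt{\log(1/\xi)}$ & $\xi^{1/15}\sqrt{\log(1/\xi)}$\\
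(\ref{compare}) & $\xi^{1/3}n^{2/3}+n^{-2/3}\log(1/\xi)$ & $\xi^{1/15}$\\
$b_\pm\neq1$ & $\sqrt\eta\,n^{1/3}$ & $\xi^{1/6}$\\
$n'\neq n$ & $n^{-2/3}\log n$ & $\xi^{4/15}\log(1/\xi)$\\
\hline
\end{tabular}
\caption{The error terms entering (\ref{twosided}).}\label{tab}
\end{table}

Writing $\alpha_n=A_n/(n\log2)$, we conclude that for every $n$ in the range (\ref{window})
\begin{equation}\label{twosided}
\Big|\frac{\gL}{(2\pi)^{2/3}\xi^{4/3}}-\alpha_n\Big|\le C\xi^{1/15}\sqrt{\log(1/\xi)} .
\end{equation}
The first term on the left does not depend on $n$, and the second does not depend on $\xi$. This forces both to converge. Indeed, given a large $n$, choose $\xi=n^{-5/2}$ and apply (\ref{twosided}) to $n$ and to any $m\in[n,2n]$. We get $|\alpha_m-\alpha_n|\le Cn^{-1/6}\sqrt{\log n}$, which is summable along $n,2n,4n,\dots$. Hence there is a finite limit
\begin{equation}\label{ad}
a_d\equiv\lim_{n\to\infty}\frac{A_n}{n\log2},\qquad|\alpha_n-a_d|\le Cn^{-1/6}\sqrt{\log n},
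\end{equation}
and $a_d\ge1/20$ by (\ref{positive}). Combining (\ref{twosided}) and (\ref{ad}) proves our main result. \emph{For every $d\ge2$ and every admissible kernel $K$, as $\xi\to0$,}
\begin{equation}\label{main}
\boxed{\ \gL=(2\pi)^{2/3}a_d\,\xi^{4/3}+O\Big(\xi^{7/5}\sqrt{\log(1/\xi)}\Big).\ }
\end{equation}
The coefficient is independent of $K$, which does not appear in (\ref{A}).

For $d=2$, a dilation of both axes by $2^n$ turns (\ref{A}) into the mean maximal action per unit length studied in \cite{OPW,OP}. There it is shown to be $a^*\log2^n+O(1)$, which is sharper than (\ref{ad}) in this case and identifies $a_2=a^*$. In the normalization of \cite{PR}, equation (\ref{main}) becomes
\begin{equation}
\gL=\frac{a^*}{(2\kappa)^{2/3}}\,\big(1+o(1)\big),\qquad\kappa\to+\infty,
\end{equation}
to be compared with $\gamma_L=-1/(8\pi\kappa)$.

\section{Tensor fluctuations}\label{sec:tensor}

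At an asymptotically safe fixed point the metric propagator is expected to scale like $1/|p|^d$, as in (\ref{prop}), but it carries indices. In this section we compute the leading logarithm of the distance for Gaussian fluctuations of this type.

Let $H_{\mu\nu}$ be a centered, stationary, symmetric Gaussian tensor field with spectral density $S_n(p)\,\Pi_{\mu\nu\alpha\beta}(\hat p)$, where $\hat p=p/|p|$. We take $\Pi$ to be positive semi-definite, $O(d)$ covariant, and polynomial in $\hat p$. Let $D_n$ now be the distance in the metric $g=\exp(2\xi H)$. By covariance $\Pi_{1111}$ is a polynomial in $\hat p_1^2$, so section \ref{sec:brown} applies to $\psi=H_{11}$ with
\begin{equation}\label{sigma}
\sigma^2=\Pi_{1111}(\hat p)\big|_{\hat p_1=0}.
\end{equation}
The proof of (\ref{good}) applies equally to the operator norm of $H$, and we define $\G$ and $\eta$ accordingly. We assume
\begin{equation}\label{window2}
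\log^2(1/\xi)\le n\le\xi^{-2/5},
\end{equation}
so that $\eta\le Cn^{-3/2}$, and we put $\delta=n^{-1/3}$.

On $\G$, a Euclidean unit tangent vector $\dot P$ has $g$-norm $1+\xi H(\dot P,\dot P)+O(\eta^2)$. Since $|\dot P-e_1|^2=2e$, with $e$ the excess of section \ref{sec:graphs},
\[
\xi\,|H(\dot P,\dot P)-H_{11}|\le2\eta\sqrt{2e}\le\delta e+2\eta^2/\delta .
\]
Thus the $g$-length of a curve from $0$ to $e_1$ differs from $\int_P(1+\xi H_{11})ds$ by at most $2\delta(\ell-1)+C\eta^2/\delta$. For a lower bound on $D_n$ we apply (\ref{excess}) and (\ref{vdiff}) with $v=\xi H_{11}$. For an upper bound we take $P$ to be a graph and use $\ell-1\le\E(f)$. As $6\sqrt\eta\le\delta$, we obtain on $\G$
\[
J_n(1-3\delta)-C\eta^2/\delta\le D_n-1\le J_n(1+3\delta)+C\eta^2/\delta .
\]
On $\G^c$ we have $D_n\le e^{\xi\|H\|_\infty}$, so this event contributes $O(e^{-n})$ to the averages. Now use (\ref{compare}) and (\ref{ad}). In the range (\ref{window2}) the terms $\eta^2/\delta$ and $e^{-n}$ are $O(\xi^{4/3}n^{2/3})$, and the error in (\ref{compare}) is $O(n^{5/6})$. Therefore
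\begin{equation}\label{tensor}
\boxed{\ \av{D_n}=1-\Big[(2\pi\sigma^2)^{2/3}a_d+O\big(n^{-1/6}\sqrt{\log n}\big)\Big]\,\xi^{4/3}\log\frac\Lambda k .\ }
\end{equation}

A linearized diffeomorphism adds a term $p_\mu\varepsilon_\nu+p_\nu\varepsilon_\mu$ to $H_{\mu\nu}$, whose $11$-component vanishes at $p_1=0$. By (\ref{sigma}), \emph{the leading coefficient in (\ref{tensor}) is gauge independent.} Suppose for example that $\Pi=w_2P^{TT}+w_0\,\delta_{\mu\nu}\delta_{\alpha\beta}$ up to gauge terms, with $P^{TT}$ the transverse traceless projector. Then
\[
\sigma^2=w_0+\frac{d-2}{d-1}\,w_2 .
\]
Since $\xi^2$ plays the role of the dimensionless Newton constant, the logarithm in (\ref{tensor}) is proportional to its power $2/3$.

\section{Conclusions and outlook}

We have determined the weak coupling asymptotics of the anomalous dimension of the geodesic length for log-correlated conformal metrics in every dimension. Equation (\ref{main}) removes the logarithm from the lower bound in (\ref{known}), supplies the matching upper bound, and identifies the constant. In particular $\gL/\gamma_L\to-\infty$ as $\xi\to0$. No approximation which is analytic in $\xi^2$ can reproduce this behaviour, so (\ref{main}) provides a test for future truncations of the composite operator flow.

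Three limitations should be kept in mind. First, $a_d$ is characterized by (\ref{A}) and (\ref{ad}), but we have no closed formula for it. Second, for tensor fluctuations we have established the logarithm only in the range (\ref{window2}). Its exponentiation would require a model in which the small scale fluctuations are isotropic with respect to the coarse grained metric, a property which is automatic in the conformal case. Third, the proofs need a Gaussian probability measure and a small coupling. They do not cover $\kappa<0$ or the wrong sign conformal mode of the Einstein--Hilbert action, and they do not give the value of $\gL$ at an interacting fixed point in four dimensions.

\appendix

\section{Liouville theory: the Hausdorff dimension}

Let $d_\gamma\ge2$ be the Hausdorff dimension of the Liouville quantum gravity metric with parameter $\gamma\in(0,2)$. The matter central charge is $c_{\rm m}=25-6(2/\gamma+\gamma/2)^2$. For the two dimensional free field with a heat kernel cutoff it is known \cite{DG,DDDF,GM,GP2} that the distance exponent satisfies
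\begin{equation}\label{dict}
\gL\big|_{\xi=\gamma/d_\gamma}=1-\frac{2+\gamma^2/2}{d_\gamma}.
\end{equation}
Up to a continuous additive field, which does not affect the exponent, this cutoff corresponds to a Gaussian kernel $K$ \cite{DDDF,DGZ}.

The exponent is the same for our compactly supported kernels. To see this, construct both fields from one white noise in momentum space, with amplitudes $\sqrt{S_n}$ and $\sqrt{\bar S_n}$ and profiles $F$ and $\bar F$. Their difference has variance at most
\[
\int d^2p\,|S_n-\bar S_n|\le2\int_0^\infty\frac{dz}z\,|F(z)-\bar F(z)|\le C,
\]
and its $j$-th derivatives have variance $O(4^{jn})$. The covering argument preceding (\ref{good}) bounds it by $C\sqrt n$ on $\U$ with probability tending to one. The two values of $\log D_n$ thus differ by $O(\sqrt n)$. Each of them is within $O(\sqrt n)$ of its median in probability, by Gaussian concentration, because $\log D_n$ is $\xi$-Lipschitz in the supremum norm of the field. Hence the exponents agree.

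We can now insert (\ref{main}) into (\ref{dict}). Since $\xi\le\gamma/2$, we first obtain $d_\gamma=2+O(\gamma^{4/3})$, and so $\xi=\frac\gamma2(1+O(\gamma^{4/3}))$. A second substitution gives, as $\gamma\to0$,
\begin{equation}
\boxed{\ d_\gamma=2+(2\pi^2)^{1/3}a^*\,\gamma^{4/3}+O\Big(\gamma^{7/5}\sqrt{\log(1/\gamma)}\Big).\ }
\end{equation}
Equivalently, $d_\gamma-2\sim2a^*(12\pi/|c_{\rm m}|)^{2/3}$ as $c_{\rm m}\to-\infty$. Watabiki's formula \cite{Wat}, which has $d_\gamma-2=O(\gamma^2)$, was already excluded at small $\gamma$ by \cite{DGo}. The present result also excludes the alternative $2+\gamma^2/2+\gamma/\sqrt6$ considered in \cite{DG}.

\begin{thebibliography}{99}
\small
\bibitem{W} S.~Weinberg, in \emph{General Relativity: An Einstein Centenary Survey}, Cambridge University Press (1979).
\bibitem{R} M.~Reuter, Phys.\ Rev.\ D 57 (1998) 971.
\bibitem{PR} C.~Pagani and M.~Reuter, \emph{Composite operators in Asymptotic Safety}, arXiv:1611.06522.
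\bibitem{BP} M.~Becker and C.~Pagani, \emph{Geometric operators in the asymptotic safety scenario for quantum gravity}, arXiv:1810.11816.
\bibitem{HKS} W.~Houthoff, A.~Kurov and F.~Saueressig, \emph{On the scaling of composite operators in Asymptotic Safety}, arXiv:2002.00256.
\bibitem{KS} A.~Kurov and F.~Saueressig, \emph{On characterizing the quantum geometry underlying Asymptotic Safety}, arXiv:2003.07454.
\bibitem{DGo} J.~Ding and S.~Goswami, Commun.\ Pure Appl.\ Math.\ 72 (2019) 2331, arXiv:1610.09998.
\bibitem{DG} J.~Ding and E.~Gwynne, Commun.\ Math.\ Phys.\ 374 (2020) 1877, arXiv:1807.01072.
\bibitem{GP} E.~Gwynne and J.~Pfeffer, \emph{Bounds for distances and geodesic dimension in Liouville first passage percolation}, arXiv:1903.09561.
\bibitem{CC} C.~Cardoso-Perell\'o and A.~Contreras-Hip, \emph{Improved bounds for the Hausdorff dimension of Liouville quantum gravity}, arXiv:2612.08222.
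\bibitem{DGZ} J.~Ding, E.~Gwynne and Z.~Zhuang, \emph{Tightness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension}, arXiv:2310.03996.
\bibitem{CZ} A.~Contreras Hip and Z.~Zhuang, \emph{Bounds on the distance exponent for higher-dimensional Liouville first passage percolation}, arXiv:2504.09141.
\bibitem{OPW} F.~Otto, M.~Palmieri and C.~Wagner, \emph{On minimizing curves in a Brownian potential}, arXiv:2503.12471.
\bibitem{OP} F.~Otto and M.~Palmieri, \emph{Quantitative homogenization of the maximal action of curves in a Brownian potential}, arXiv:2604.27519.
\bibitem{COP} X.~Cheng, F.~Otto and M.~Palmieri, \emph{Asymptotics of a planar isoperimetric problem with a white-noise volume term}, arXiv:2609.08726.
\bibitem{LS} T.~Leighton and P.~Shor, Combinatorica 9 (1989) 161.
\bibitem{T} M.~Talagrand, \emph{Upper and Lower Bounds for Stochastic Processes}, Springer (2014).
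\bibitem{AT} R.~Adler and J.~Taylor, \emph{Random Fields and Geometry}, Springer (2007).
\bibitem{RW} T.~Ried and C.~Wagner, \emph{Large scale regularity and correlation length for almost length-minimizing random curves in the plane}, preprint.
\bibitem{BS} M.~Sh.~Birman and M.~Z.~Solomjak, Math.\ USSR Sbornik 2 (1967) 295.
\bibitem{CGGK} J.~T.~Cox, A.~Gandolfi, P.~Griffin and H.~Kesten, Ann.\ Appl.\ Probab.\ 3 (1993) 1151.
\bibitem{DDDF} J.~Ding, J.~Dub\'edat, A.~Dunlap and H.~Falconet, Publ.\ Math.\ IH\'ES 132 (2020) 353, arXiv:1904.08021.
\bibitem{GM} E.~Gwynne and J.~Miller, Invent.\ Math.\ 223 (2021) 213.
\bibitem{GP2} E.~Gwynne and J.~Pfeffer, \emph{KPZ formulas for the Liouville quantum gravity metric}, Trans.\ Amer.\ Math.\ Soc.\ 375 (2022).
\bibitem{Wat} Y.~Watabiki, Prog.\ Theor.\ Phys.\ Suppl.\ 114 (1993) 1.
\end{thebibliography}

\end{document}
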